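\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{introconj}{Conjecture}
\newtheorem{introthm}[introconj]{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ass}[thm]{Assumption}
\numberwithin{equation}{section}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}\newcommand{\D}{\mathbb D}
\newcommand{\cE}{\mathcal E}\newcommand{\cH}{\mathcal H}\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}\newcommand{\cS}{\mathcal S}\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}\newcommand{\fH}{\mathfrak H}\newcommand{\fd}{\mathfrak d}
\newcommand{\tp}{{}^t\!}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\OO}{O}
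\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\IM}{Im}\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\sh}{sh}\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[Hyperbolic manifolds and the motivic action]{Hyperbolic manifolds, coherent cohomology of Siegel varieties, and the motivic action in all degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Over any totally real field, the theta lift from $\OO(2n-1,1)$ to $\Sp_{2n}$ takes tempered Betti cohomology to the coherent cohomology of Hilbert--Siegel varieties in the irregular weight $n$. We prove that it preserves both algebraicity and norms, in every degree. Oh's motivic action conjecture for the lifts is therefore equivalent to the metric form of the Prasanna--Venkatesh conjecture, and the Hodge star provides the generalized complex conjugations that Oh asked for. We deduce Oh's conjecture in all degrees for infinitely many Hilbert--Siegel cusp forms of genus two over each totally real field. Algebraicity comes from the equivariant cohomology of a line bundle of positive index on an abelian scheme.
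\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
A Hecke eigensystem often occurs in several degrees of cohomology. The motivic action conjectures attribute this to an exterior algebra built from the motivic cohomology of the adjoint motive. There are two archimedean versions. Prasanna and Venkatesh \cite{PV} treat the Betti cohomology of non-Hermitian locally symmetric spaces. Oh \cite{Oh} treats the coherent cohomology of Shimura varieties in irregular weight, where different degrees are filled by different members of an archimedean $L$-packet.

Let $\Pi$ be a cuspidal representation whose infinity type is a nondegenerate limit of discrete series. Write $\cH^k$ for the $\Pi_f$-part of coherent cohomology in degree $k$, and $\cM$ for $H^1_M((\Ad\Pi)_{\mathbb Z},\Qb(1))$. These carry the Petersson metric and the regulator metric. In our examples the lowest degree is $0$.

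\begin{introconj}[{\cite[Conjecture 1]{Oh}}]\label{Oh}
There is an isometry of graded $\Qb$-vector spaces
\[\wedge^*\cM^*\otimes\cH^0\cong\bigoplus_k\cH^k.\]
\end{introconj}

The metric on $\cM$ presupposes that the regulator is injective. We always take $\cM$ modulo the kernel of the regulator, and we prove nothing about that kernel.

Both conjectures predict entire period matrices, but most of the evidence comes from $L$-values and concerns the extreme degrees. Assuming conjectures of Beilinson and Lapid--Mao, and up to an archimedean integral, Oh verifies Conjecture \ref{Oh} for $\Sp_4$ and $\mathrm{SU}(2,1)$ over $\Q$. Only two degrees occur there. Horawa and Prasanna \cite{HP} prove a finer statement for $\mathrm{GSp}_4/\Q$ for lifts of Hilbert modular forms. For lifts of Bianchi forms they compare their conjecture with that of \cite{PV}, again through $L$-values, and they ask whether the Hermitian and non-Hermitian conjectures are related in greater generality. In intermediate degrees the evidence consists of determinant identities and numerical computations \cite{Hor}, and of a relation coming from analytic torsion \cite{PV}.

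We answer the question of Horawa and Prasanna for products of odd-dimensional hyperbolic spaces. Let $F$ be totally real of degree $d$, and let $n\ge2$. Let $V$ be a quadratic space over $F$ that has signature $(2n-1,1)$ at $\delta\ge1$ real places and is positive definite at the others. A tempered cuspidal representation $\sigma$ of $\SO(V)$ that has cohomology with trivial coefficients contributes a space $\cE^k$ of dimension $\binom\delta k$ to Betti cohomology in degree $(n-1)\delta+k$.

\begin{introthm}\label{Main}
Let $\sigma$ satisfy Assumption \ref{Ass}. Then its theta lift to $\Sp_{2n}/F$ has a cuspidal constituent $\Pi$, holomorphic of weight $n$, for which the lift induces $\Qb$-linear isometric embeddings
\[\Psi:\cE^k\hookrightarrow\cH^k\qquad(0\le k\le\delta).\]
If $\delta=d$ they are bijective. In that case Conjecture \ref{Oh} for $\Pi$ is equivalent to the metric form \eqref{PVmetric} of the Prasanna--Venkatesh conjecture for $\sigma$.
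\end{introthm}

For $n=2$ the theorem applies to every cuspidal representation $\pi$ of $\PGL_2$ over a CM field that has cohomology with trivial coefficients and satisfies $\Ad\pi\not\cong\Ad\pi^c$, where $c$ is complex conjugation (Lemma \ref{PGL2}). No conjecture on periods or $L$-values is used. Arthur's classification \cite{Art} is used only for surjectivity. When the Betti periods can be computed, we obtain Conjecture \ref{Oh} itself.

\begin{introthm}\label{Dih}
Let $E$ be a CM field with maximal totally real subfield $F$, and let $E'$ be a CM field quadratic over $E$. Let $\pi$ be a representation of $\PGL_2(\A_E)$ as above that is induced from a Hecke character of $E'$. Then Conjecture \ref{Oh} holds, in all degrees $0,\dots,d$, for the lift $\Pi$ of $\pi$ to $\Sp_4/F$. Here $\cM$ is spanned by the units of $E'$ of norm one to $E$.
\end{introthm}

There are infinitely many such $\pi$ for each $E'/E$. For $d\ge2$ we also show that the decomposition of $\cH^1\otimes\C$ by members of the $L$-packet is not defined over $\Qb$. Such behavior was predicted for Hilbert modular forms in \cite[\S5.1]{Oh}.

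\subsection{Rational classes in intermediate degrees}
When $\dim\cH^k>1$, Hecke operators cannot single out a rational class, and Oh poses the problem of producing one \cite[\S1.5]{Oh}. Our source of classes is the abelian scheme $\Lambda\otimes\mathcal A$, where $\Lambda\subset V$ is a lattice and $\mathcal A$ is the universal abelian scheme. The quadratic form defines a line bundle on it of index $n\delta$, invariant under an arithmetic group $\Gamma\subset\SO(V)$. This bundle has no cohomology below degree $n\delta$, so its invariant classes in that degree lift uniquely to $\Gamma$-equivariant cohomology. Restriction to the zero section gives an algebraic class on the product of the Siegel variety and $B\Gamma$. We show that it is represented by a theta form. Thus all K\"unneth components of that form are algebraic at once.

The component of coherent degree zero is the theta form of Kudla and Millson \cite{KM}, and the next one is the transgression by which they prove holomorphy. Our formula for the whole form follows Mathai and Quillen \cite{MQ}; compare \cite{Gar,Bra}. The use of equivariant coherent cohomology of abelian schemes to prove algebraicity is borrowed from Kings and Sprang \cite{KS}. Indefinite theta series were related to line bundles on abelian varieties by Polishchuk \cite{Pol}. The lift from $\OO(3,1)$ to $\Sp_4$ is that of \cite{HST}.

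\subsection{Generalized complex conjugations}
On the Betti side one representation fills all degrees, and the partial Hodge stars pass between them. Under the theta lift, a Hodge star at a real place exchanges the holomorphic limit of discrete series with its neighbor. We show that the two archimedean integrals in the Rallis inner product formula are equal. The Hodge stars therefore become linear, Hecke-equivariant isometries between different automorphic representations. For these lifts they are the operations sought in \cite[\S5.2]{Oh}.

\subsection{Summary}
The two sides are set up in \S\ref{Setup}. Algebraicity is proved in \S\ref{Rat}. In \S\ref{Norm} we compare norms and prove Theorem \ref{Main}. Theorem \ref{Dih} is proved in \S\ref{DihSec}.

\subsection{Problems and questions}
\begin{enumerate}
\item Neither conjecture is proved here for a general $\sigma$. That would require motivic classes which we cannot construct.
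\item We treat only trivial coefficients. Jets along the zero section should give the other weights.
\item The abelian scheme and its line bundle have integral models. Does the resulting lift commute with derived Hecke operators?
\end{enumerate}

\subsection{Notation}
We regard $\Qb$ as a subfield of $\C$, and \emph{rational} means defined over $\Qb$. Put $e(t)=e^{2\pi it}$. Let $\A$ and $\fd$ be the adeles and the different of $F$. Let $\Sigma$ be the set of real places where $V$ is indefinite, with a fixed ordering. Put $H=\SO(V)$ and $G=\Sp_{2n}/F$.

Elements of $V^n$ are rows, and $(x,x')$ is the $n\times n$ matrix of inner products. The symbol $\Tr$ is the sum over the real places of the matrix trace. We write $\rho$ for the Weil representation attached to the standard additive character. The space $\cS_f$ of $\Qb$-valued Schwartz functions on $V(\A_f)^n$ is stable under $G(\A_f)\times\OO(V)(\A_f)$.

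\section{The two motivic action conjectures}\label{Setup}
\subsection{Betti cohomology}
Put $\D=\prod_{v\in\Sigma}\{\nu\in V_v:(\nu,\nu)=-1\}$. Each factor consists of two copies of hyperbolic space. The group $H(F_v)$ acts on it transitively, preserves an orientation, and has stabilizer $K_v\cong\SO(2n-1)$. For a neat open compact subgroup $U\subset H(\A_f)$ let
\[M_U=H(F)\backslash\D\times H(\A_f)/U.\]
Harmonic cusp forms on $M_U$ are rapidly decreasing. They define classes in $H^*_c(M_U,\C)$ and inject into $H^*(M_U,\C)$ \cite{Bor}. If $\eta$ has degree $n-1$ in each factor and $J\subset\Sigma$, let $\eta_J$ be the result of applying the Hodge star in the factors $v\in J$. The $\eta_J$ are orthogonal and have the same norm.

\begin{ass}\label{Ass}
The representation $\sigma$ of $H(\A)$ is generated by a harmonic cusp form $\eta\ne0$ on $M_U$ of degree $n-1$ in each factor. It is thus a finite sum of irreducible cuspidal representations. We require the following.
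\begin{itemize}
\item[(TEMP)] The summands are tempered and nearly equivalent. For $v\in\Sigma$, the element $-1\in H(F_v)$ acts by $(-1)^n$.
\item[(OUT)] For some finite place $w$, no irreducible constituent of $\sigma|_{H(F_w)}$ is conjugate to a constituent of $\sigma|_{H(F_w)}$ by an element of $\OO(V_w)$ of determinant $-1$.
\item[(L)] The partial standard $L$-function $L^S(s,\sigma)$ is holomorphic and nonzero at $s=1$.
\item[(RAT)] The span of the classes $[\eta_J]$ in $H_c^*(M_U,\C)$ is defined over $\Qb$.
\end{itemize}
\end{ass}

Condition (RAT) holds whenever this span is a Hecke eigenspace. Let $\cE^k$ be the space of rational classes in the span of the $[\eta_J]$ with $|J|=k$, with its $L^2$ metric. We scale $\eta$ so that $[\eta]\in\cE^0$.

\begin{lem}\label{PGL2}
Let $E/F$ be a CM extension, and let $V$ be the space of $2\times2$ Hermitian matrices over $E$ with the form $-\det$. Let $\pi$ be a cuspidal representation of $\PGL_2(\A_E)$ that has cohomology with trivial coefficients, and suppose $\Ad\pi\not\cong\Ad\pi^c$. Then the pullback along the isogeny $H\to\mathrm{Res}_{E/F}\PGL_2$ of a suitable translate of the harmonic newform of $\pi$ satisfies Assumption \ref{Ass}. Pullback identifies $\cE^*$ with the multiplicity space of $\pi_f$ in Betti cohomology.
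\end{lem}
\begin{proof}
The isogeny is surjective on real points. So some translate by $\PGL_2(\A_{E,f})$ of the newform of degree $(1,\dots,1)$ has nonzero pullback. By multiplicity one, the $2^d$ partial stars of the newform span a Hecke eigenspace. Pullback commutes with the stars, which gives (RAT) and the last claim.

The representation $\pi$ is tempered by \cite{ACC}, and $-1$ lies in the kernel of the isogeny. This gives (TEMP).

By strong multiplicity one, $\Ad\pi$ and $\Ad\pi^c$ differ at infinitely many unramified places. Such a place lies over a split place $w=w_1w_2$ of $F$, and $\pi_{w_1}$ is not a twist of $\pi_{w_2}$. The restrictions of these two representations to $\SL_2(F_w)$ are then disjoint. An element of determinant $-1$ exchanges the two factors of $\mathrm{Spin}(V_w)=\SL_2\times\SL_2$, so (OUT) follows.

Finally, $L^S(s,\sigma)$ is one of the two Asai $L$-functions of $\pi$. Neither vanishes at $s=1$ \cite{Sha}. Their product $L^S(s,\pi\times\pi^c)$ is holomorphic there, so (L) holds.
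\end{proof}

\subsection{Coherent cohomology}
Let $\fH$ be the product of $d$ Siegel half spaces of genus $n$. For a neat congruence subgroup $\Gamma'\subset G(F)$, let $Y=\Gamma'\backslash\fH$, with its model over $\Qb$. Let $X$ be a smooth projective toroidal compactification, and let $\omega$ be the determinant of the Hodge bundle on $X$. Put $H^k=\varinjlim H^k(X,\omega^n)$, a representation of $G(\A_f)$ over $\Qb$.

A $\bar\partial$-closed automorphic $(0,k)$-form of weight $n$ defines a class in $H^k\otimes\C$, whose restriction to $Y(\C)$ is its Dolbeault class. Harmonic cusp forms inject into $H^k\otimes\C$, and this space is computed by the complex of all automorphic forms \cite{Har,Su}. We use the invariant metric on $\fH$ for which, at $\tau=i1_n$ in each factor,
\begin{equation}\label{metric}
|d\bar\tau_{aa}|^2=16,\qquad|d\bar\tau_{ab}|^2=8\quad(a\ne b).
\end{equation}

Let $\Pi_f$ be an irreducible admissible representation of $G(\A_f)$ over $\Qb$, with an invariant norm on $\Pi_f\otimes\C$. Let $\cH^k$ be the space of equivariant maps $\Pi_f\to H^k$ whose images consist of classes of harmonic cusp forms. It inherits a Petersson metric. For the lifts with $\delta=d$ we will see that every equivariant map qualifies. If $\Pi_f$ has a newvector, as is assumed in \cite{Oh}, evaluation at that vector then gives the space used there.

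\subsection{The motivic side}\label{Mot}
Let $\cM_\sigma$ be the adjoint motivic cohomology of $\sigma$, again modulo the kernel of the regulator. The action defined in \cite{PV} is isometric \cite[\S1.4]{PV}. Their conjecture that it is rational therefore implies that there is a graded isometry
\begin{equation}\label{PVmetric}
\wedge^*\cM_\sigma^*\otimes\cE^0\cong\bigoplus_k\cE^k.
\end{equation}
We call this the metric form of their conjecture. In \eqref{PVmetric} and in Conjecture \ref{Oh} we use the same algebraic multiple of the trace form at all real places. Changing this multiple rescales each degree by an algebraic number and affects neither statement.

Suppose that $\delta=d$ and that $\Pi$ is a lift of $\sigma$ of weight $n$. Both conjectures presuppose adjoint motives. We take them to respect the decomposition $\mathfrak{so}_{2n+1}=\mathfrak{so}_{2n}\oplus\C^{2n}$ of the adjoint parameter, so that $\Ad\sigma$ is a summand of $\Ad\Pi$. The Deligne cohomology of $\Ad\sigma$ has one line for each real place \cite[\S1.2]{PV}. So does that of $\Ad\Pi$ \cite[\S B.3]{Oh}, because the Harish-Chandra parameter $(n-1,\dots,1,0)$ lies on exactly one wall. The complementary summand thus has no Deligne cohomology. Hence
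\begin{equation}\label{sameM}
\cM=\cM_\sigma,
\end{equation}
and the two metrics agree up to one algebraic factor.

\section{Rationality of the theta lift}\label{Rat}
Let $B$ be a complex manifold and $N$ a real manifold. A \emph{mixed form} on $B\times N$ is a differential form modulo the ideal generated by the $(1,0)$-forms of $B$. The exterior derivative induces $D=\bar\partial_B+d_N$ on mixed forms. This operator makes sense with coefficients in a holomorphic line bundle on $B$.

For $\phi\in\cS_f$ we will define a $D$-closed mixed form $\theta_\phi$ of degree $n\delta$ on $Y\times M_U$, with values in $\omega^n$, for small enough levels. Fix a Haar measure on $H(\A_f)$ for which open compact subgroups have volume in $\Q$. For a harmonic cusp form $\xi$ of degree $(n-1)\delta+k$, put
\[\Theta(\phi,\xi)=\vol(U)\int_{M_U}\theta_\phi\wedge\xi.\]
This is a $\bar\partial$-closed automorphic $(0,k)$-form of weight $n$.

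\begin{thm}\label{Rational}
There is a constant $c\in\C^\times$, depending only on $V$, with the following property. If $\phi\in\cS_f$, $k<nd$, and $[\xi]\in H_c^{(n-1)\delta+k}(M_U,\Qb)$, then the class $c\,[\Theta(\phi,\xi)]$ is rational.
\end{thm}

It is essential that $c$ does not depend on $k$.

\subsection{The theta form}
Let $u\in\R^n$ be a row and $y$ a positive definite symmetric $n\times n$ matrix. For $p\in\R^n$ put $\zeta=u+\frac i4py^{-1}$. Define an $n$-form in $(u,y)$ by integrating over the parameter $p$:
\[\Phi=\int_{\R^n}e(p\,\tp\zeta)\,d\zeta_1\wedge\dots\wedge d\zeta_n\,|dp|.\]
For fixed $p$ the integrand is the pullback of a holomorphic form of top degree on $\C^n$. So $\Phi$ is closed. The substitution $p\mapsto p\,\tp a$ shows that $\Phi$ is invariant under $(u,y)\mapsto(ua^{-1},ay\,\tp a)$ when $\det a>0$, and changes sign when $\det a<0$. Evaluating the Gaussian integral gives
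\begin{equation}\label{Phi}
\Phi=\bigwedge_{a=1}^n\Big(du_a+\frac1{8\pi}\sum_bd(y^{-1})_{ba}\frac\partial{\partial u_b}\Big)\Big(\det(2y)^{1/2}e^{-2\pi uy\,\tp u}\Big).
\end{equation}
In particular, its integral over $u\in\R^n$ is $1$.

For $x\in(V\otimes_\Q\R)^n$, $\tau\in\fH$, $z\in(V\otimes_\Q\C)^n$ and $\nu\in\D$, put
\[e_x=e\big(\Tr(\tfrac12(x,x)\tau+(x,z))\big),\quad y=\IM\tau,\quad w=x+(\IM z)y^{-1},\quad u_v=-(w_v,\nu_v).\]
Define a mixed form on $(\fH\times(V\otimes\C)^n)\times\D$ by
\[\varphi(x)=e_x\bigwedge_{v\in\Sigma}\Phi(u_v,y_v).\]
It is $D$-closed because $e_x$ is holomorphic. It is a Schwartz function of $x$ because $(w,w)+2(w,\nu)^2$ is positive definite on $V_v$. It is equivariant for $H(F\otimes\R)$. It is a product of local forms $\varphi_v$, and for $v\notin\Sigma$ the factor is the usual Gaussian.

Fix $v\in\Sigma$ and an orthogonal basis $e_0,\dots,e_{2n-1}$ of $V_v$ with $(e_0,e_0)=-1$ and $(e_\alpha,e_\alpha)=1$ for $\alpha\ge1$. Write $x_{\alpha a}$ and $z_{\alpha a}$ for the coordinates. At $\nu=e_0$ write $d\nu=\sum_{\alpha\ge1}\varpi_\alpha e_\alpha$. Let
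\[\varphi_0=e^{-\pi\sum x_{\alpha a}^2},\qquad A_{\alpha a}=\sqrt\pi\Big(x_{\alpha a}-\frac1{2\pi}\frac\partial{\partial x_{\alpha a}}\Big).\]
The $A_{\alpha a}$ are the creation operators, normalized so that $[A_{\alpha a}^*,A_{\alpha a}]=1$.

\begin{prop}\label{Form}
\hfill
\begin{enumerate}
\item At $(\tau,z,\nu)=(i1_n,0,e_0)$, the form $\varphi_v$ is a nonzero constant times
\begin{equation}\label{Fock}
\bigwedge_{a=1}^n\Big(\sum_{\alpha\ge1}A_{\alpha a}\varpi_\alpha-\frac i4\sum_bA_{0b}\,d\bar\tau_{ba}-i\sqrt\pi\,d\bar z_{0a}\Big)\varphi_0.
\end{equation}
\item For $g$ in the real Jacobi group, $\varphi|g=\rho(g)\varphi$. Here $\rho$ is the Schr\"odinger--Weil representation, and the slash operator is defined by
\begin{align*}
\varphi|[l,l']&=e\big(\Tr(\tfrac12(l,l)\tau+(l,z))\big)\,\varphi(\tau,z+l\tau+l'),\\
\varphi|g&=\prod_v\det(j_v)^{-n}\,e\big(-\tfrac12\Tr((z,z)j^{-1}\mathsf c)\big)\,\varphi(g\tau,zj^{-1}),
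\end{align*}
for $l,l'\in(V\otimes\R)^n$, $g=\left(\begin{smallmatrix}\mathsf a&\mathsf b\\\mathsf c&\mathsf d\end{smallmatrix}\right)\in G(F\otimes\R)$ and $j=\mathsf c\tau+\mathsf d$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) At this point, modulo $(1,0)$-forms,
\[u_a=x_{0a},\qquad du_a=\tfrac i2d\bar z_{0a}-\sum_{\alpha\ge1}x_{\alpha a}\varpi_\alpha,\qquad d(y^{-1})=-\tfrac i2d\bar\tau.\]
The product of $e_x$ and the Gaussian in \eqref{Phi} is $2^{n/2}\varphi_0$. Moreover $e_x\circ\partial/\partial x_{0b}\circ e_x^{-1}=-2\sqrt\pi A_{0b}$. Since $\varpi_\alpha\wedge\varpi_\alpha=0$, no $x_{\alpha a}$ with $\alpha\ge1$ occurs twice in a term. So $x_{\alpha a}$ may be replaced by $A_{\alpha a}/(2\sqrt\pi)$. This gives \eqref{Fock}.

(2) It is enough to work at $v\in\Sigma$. For $[l,l']$ and for real translations of $\tau$, the identity follows from the definition. For $g=\mathrm{diag}(a,\tp a^{-1})$ with $\det a>0$, it follows from the invariance of $\Phi$. Together with $H(F_v)$, these elements act transitively on the triples $(\tau,z,\nu)$. It remains to check the identity at the point in (1), for $g$ in the stabilizer of $i1_n$.

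For such $g$ the matrix $j$ is unitary. At our point $g^*d\bar z=d\bar z\,\tp j$ and $g^*d\bar\tau=j\,d\bar\tau\,\tp j$. The formulas of the Fock model give, for the rows $A_\alpha=(A_{\alpha a})_a$,
\[\rho(g)^{-1}\varphi_0=\det(j)^{n-1}\varphi_0,\quad\rho(g)^{-1}A_\alpha\rho(g)=A_\alpha\tp j\ \ (\alpha\ge1),\quad\rho(g)^{-1}A_0\rho(g)=A_0j^{-1}.\]
Thus $\rho(g)^{-1}g^*$ multiplies the row of $n$ factors in \eqref{Fock} by $\tp j$ on the right. It therefore multiplies \eqref{Fock} by $\det(j)^n$, as required.
\end{proof}

For $\phi\in\cS_f$ set
\[\vartheta_\phi=\sum_{x\in V^n}\phi(x)\varphi(x),\qquad\theta_\phi(\tau,\nu,h)=\vartheta_{\rho(h)\phi}|_{z=0}\quad(h\in H(\A_f)).\]
By Proposition \ref{Form}(2), the coefficients of $\theta_\phi$ are theta kernels for the dual pair $(G,\OO(V))$. So $\theta_\phi$ descends to $Y\times M_U$ for small levels, and $\phi\mapsto\Theta(\phi,\xi)$ is $G(\A_f)$-equivariant.

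\subsection{Line bundles of positive index}
The next lemma will be used twice. Let $Z$ be a smooth connected projective variety, $p:B\to Z$ an abelian scheme, and $\cL$ a line bundle on $B$, all over $\Qb$. Assume that $\cL$ is nondegenerate of index $\iota$ on the fibers. Let a group $\Gamma$ act on $(B,\cL)$ over $\Qb$, by automorphisms of the abelian scheme and trivially on $0^*\cL$. Let $\Gamma$ also act freely and properly on a contractible manifold $\D^+$. Finally, let $\mathcal G$ be a finite group of automorphisms of $(B_\C,\cL)$ covering translations by torsion sections, and let $\cS$ be an irreducible representation of $\mathcal G$ over $\Qb$.

\begin{lem}\label{Index}
Let $\phi\mapsto\vartheta_\phi$ be a $\mathcal G$-equivariant linear map from $\cS$ to the $\Gamma$-invariant, $D$-closed, $\cL$-valued mixed forms of degree $\iota$ on $B(\C)\times\D^+$. Assume that it induces an isomorphism $\cS_\C\to H^\iota(B_\tau,\cL)$ for every $\tau\in Z(\C)$. Then there is $c\in\C^\times$ such that
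\[c\int_C0^*\vartheta_\phi\in H^{\iota-m}(Z,0^*\cL)\otimes\C\]
is rational for all $\phi\in\cS$, all $m$, and all $C\in H_m(\Gamma\backslash\D^+,\Qb)$.

If $Z$ is a point, the assumption may be replaced by $\dim\cS=|\chi(\cL)|$.
\end{lem}
\begin{proof}
The mixed forms give a fine resolution of the sheaf of sections of $\cL$ that are holomorphic on $B$ and locally constant on $\D^+$. So the $\Gamma$-invariant mixed forms compute the analytic equivariant cohomology $H^*_\Gamma(B(\C),\cL)$, compatibly with pullback to the zero section.

By the index theorem \cite[\S16]{Mum}, $R^jp_*\cL=0$ for $j\ne\iota$, and $R^\iota p_*\cL$ is a vector bundle with fibers $H^\iota(B_\tau,\cL)$. The $\vartheta_\phi$ trivialize this bundle. As $Z$ is projective and connected, it follows that
\[H^j(B_\C,\cL)=0\quad(j<\iota),\qquad H^\iota(B_\C,\cL)\cong\cS_\C.\]
The group $\Gamma$ acts trivially on the last space, since its classes come from equivariant cohomology. By the Hochschild--Serre spectral sequence, the forgetful map
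\begin{equation}\label{forget}
H^\iota_\Gamma(B,\cL)\longrightarrow H^\iota(B,\cL)
\end{equation}
is bijective, both over $\Qb$ and analytically.

Each element of $\mathcal G$ is defined over $\Qb$. Indeed, the lifts to $\cL$ of a given torsion translation are the complex multiples of a lift defined over $\Qb$, and a multiple of finite order is algebraic. So the $\Qb$-structure $H^\iota(B,\cL)$ on $\cS_\C$ is stable under $\Qb[\mathcal G]$. This algebra surjects onto $\mathrm{End}(\cS)$. Hence the $\Qb$-structure is $c\,\cS$ for some $c\in\C^\times$. By \eqref{forget}, the equivariant class of $c\,\vartheta_\phi$ is rational for $\phi\in\cS$.

Its pullback to the zero section is a rational element of
\[H^\iota_\Gamma(Z,0^*\cL)=\bigoplus_m\Hom\big(H_m(\Gamma,\Qb),H^{\iota-m}(Z,0^*\cL)\big).\]
On mixed forms this decomposition is given by integration over cycles. This proves the first claim.

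Suppose that $Z$ is a point and $\dim\cS=|\chi(\cL)|$. Then $\cS_\C\to H^\iota(B_\C,\cL)$ is bijective or zero, by irreducibility. If it is zero, all the equivariant classes vanish, because \eqref{forget} is still injective.
\end{proof}

We can work over a projective base thanks to the following lemma.

\begin{lem}\label{Test}
There is a smooth connected projective subvariety $Z\subset Y$ over $\Qb$ such that $H^k(X,\omega^n)\to H^k(Z,\omega^n)$ is injective for $k<nd$.
\end{lem}
\begin{proof}
The bundle $\omega$ is pulled back from an ample bundle on the minimal compactification, whose boundary has codimension $nd$. Let $Z$ be the intersection of $r=\dim X-nd+1$ general members of $|\omega^a|$, where $a>n$ is large. It misses the boundary. It has dimension $nd-1\ge1$, so it is smooth and connected by Bertini's theorem.

The Koszul complex resolves $\mathcal I_Z\otimes\omega^n$ by sums of the bundles $\omega^{n-ja}$ with $1\le j\le r$. Since $\omega$ is nef and big, Kawamata--Viehweg vanishing gives $H^{k+j-1}(X,\omega^{n-ja})=0$ whenever $k+j-1<\dim X$. This inequality holds for all such $j$ if $k<nd$. Hence $H^k(X,\mathcal I_Z\otimes\omega^n)=0$.
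\end{proof}

\subsection{Completion of the proof}
\begin{proof}[Proof of Theorem \ref{Rational}]
Two constants that make a nonzero class rational differ by an element of $\Qb^\times$. So it suffices to find one constant for any finite collection of pairs $(\phi,\xi)$. Choose a common level $U$, and representatives $h$ for $H(F)\backslash H(\A_f)/U$.

Let $\Lambda\subset V$ be a free $\cO_F$-lattice with $(\Lambda,\Lambda)\subset2\cO_F$, and let $\Lambda^\vee$ be its $\cO_F$-dual. Let $\cS\subset\cS_f$ be the space of functions on $(\Lambda^\vee/\Lambda)^n$. Take $\Lambda$ so small that all the $\rho(h)\phi$ lie in $\cS$. Let $\Gamma\subset H(F)$ be an arithmetic subgroup contained in every $hUh^{-1}$. We require it to preserve $\Lambda$ and each component of $\D$, and to act trivially on $\Lambda^\vee/\Lambda$. Let $\D^+$ be a component of $\D$. Replacing $\nu_v$ by $-\nu_v$ multiplies $\varphi$ by $(-1)^n$, so the choice of component will not matter.

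Take $\Gamma'$ small, and let $\mathcal A\to Y$ be the universal abelian scheme with $\cO_F$-action. Put $B=\Lambda\otimes_{\cO_F}\mathcal A$. Its fibers are
\[B_\tau=(V\otimes\C)^n/\big(\Lambda^n\tau+(\fd^{-1}\Lambda)^n\big).\]
The factors of automorphy in Proposition \ref{Form}(2) define a line bundle $\cL=\cL_0\otimes\omega^n$ on $B$, where $\cL_0$ is symmetric and rigidified. By that proposition, $\vartheta_\phi$ is a $\Gamma$-invariant $\cL$-valued mixed form on $B\times\D^+$ for $\phi\in\cS$. We restrict everything to the subvariety $Z$ of Lemma \ref{Test} and check the hypotheses of Lemma \ref{Index}.

\emph{Algebraicity of $\cL$.} The form $\frac12(\,,)$ and the polarization of $\mathcal A$ give an isogeny $B\to B^\vee$. The pullback of the Poincar\'e bundle along its graph is symmetric and rigidified, and has the same Hermitian form as $\cL_0$ on the fibers. The two bundles differ by a $2$-torsion section of $B^\vee$. So $\cL_0$ is defined over $\Qb$. The action of $\Gamma$ is the unique one respecting the rigidification, so it too is defined over $\Qb$.

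\emph{The index.} The Hermitian form is $\Tr((z,\bar z)y^{-1})$, which has $\iota=n\delta$ negative eigenvalues. The Pfaffian on the period lattice is $[\Lambda^\vee:\Lambda]^n$. Hence $\dim H^\iota(B_\tau,\cL)=\dim\cS$.

\emph{The group $\mathcal G$.} For small $\Gamma'$, the operators $[l,l']$ with $l\in(\Lambda^\vee)^n$ and $l'\in(\fd^{-1}\Lambda^\vee)^n$ generate a finite group $\mathcal G$ of automorphisms of $(B,\cL)$. They act on $\phi\in\cS$ by translation and by multiplication by characters. This representation is irreducible.

\emph{The fibers.} Fix $\tau$, $\nu$ and $x\in(\Lambda^\vee)^n$. Given an $\cL$-valued $(0,j)$-form on $B_\tau$, take its Fourier term of frequency $x$ with respect to $\RE z$, divide by $e_x$, and replace $\frac i2d\bar z$ by $d\IM z$. The result is a $j$-form in the variable $w=x+(\IM z)y^{-1}$. This operation takes $\bar\partial$ to $d$.

The pointwise norm of $e_x$ in $\cL$ is a constant times $e^{-\pi\Tr((w,w)y)}$. Since $B_\tau$ is compact, the resulting form is $O(e^{\pi\Tr((w,w)y)})$. It therefore decays rapidly on the subspace $\bigoplus_{v\in\Sigma}\nu_v\R^n$, which has dimension $\iota$. Integration over this subspace kills exact forms, so it is a functional on $H^\iota(B_\tau,\cL)$. By \eqref{Phi} it sends $\vartheta_\phi$ to $\phi(x)$. Hence $\cS_\C\to H^\iota(B_\tau,\cL)$ is injective, and so bijective.

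Lemma \ref{Index} now gives a constant $c$. Each component of $M_U$ is finitely covered by some $\Gamma\backslash\D^+$. So $c\int_C\theta_\phi$ has rational class on $Z$ for every cycle $C$ of $M_U$ with coefficients in $\Qb$.

Take $C$ to be Poincar\'e dual to $[\xi]$. Pairing $\theta_\phi$ over $Z$ with a $\bar\partial$-closed form of Serre dual type gives a closed form of moderate growth on $M_U$. Its integral against $\xi$ equals its period over $C$ \cite{Bor}. By Serre duality, $\Theta(\phi,\xi)$ and $\pm\vol(U)\int_C\theta_\phi$ have the same class on $Z$. The restriction map of Lemma \ref{Test} is injective and defined over $\Qb$. Hence $c\,[\Theta(\phi,\xi)]$ is rational.
\end{proof}

\section{Comparison of norms}\label{Norm}
We now impose Assumption \ref{Ass} and prove the following.

\begin{thm}\label{Isometry}
The forms $\Theta(\phi,\eta_J)$ are harmonic cusp forms. For all $J\subset\Sigma$ and all $\phi\in\cS_f\otimes\C$,
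\[\|\Theta(\phi,\eta_J)\|=\|\Theta(\phi,\eta)\|.\]
This norm is nonzero for some $\phi$.
\end{thm}

\subsection{The archimedean integrals}
Fix $v\in\Sigma$. The identity component of $H(F_v)$ has a unique irreducible tempered representation with nonzero cohomology. It contains the $K_v$-type $\wedge^{n-1}\C^{2n-1}$ once \cite[III.5, VI.4]{BW}. Let $\sigma_v$ be its extension to $H(F_v)$ on which $-1$ acts by $(-1)^n$. The cocycle of degree $n-1$ is $\sum_If_I\varpi_I$. Here $I$ runs over the subsets of $\{1,\dots,2n-1\}$ of size $n-1$, and the $f_I\in\sigma_v$ are orthonormal.

On $z=0$, expand \eqref{Fock} as
\[\sum_{|I'|=n}\varphi^0_{I'}\,\varpi_{I'}+\sum_{|I|=n-1}\varphi^1_I\wedge\varpi_I+\cdots.\]
Let $D_{I,a}$ be the minor of $(A_{\alpha b})$ with rows $I$ and with column $a$ omitted. Then
\[\varphi^0_{I'}=\det(A_{\alpha a})_{\alpha\in I'}\,\varphi_0,\qquad\varphi^1_I=\frac i4\sum_{a,b}(-1)^aD_{I,a}A_{0b}\varphi_0\,d\bar\tau_{ba}.\]
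Each family is orthogonal. Normalize the inner product so that $\|\varphi_0\|=1$. By \eqref{metric},
\begin{equation}\label{norms}
\|\varphi^0_{I'}\|^2=n!,\qquad\|\varphi^1_I\|^2=\frac{(n-1)!}{16}\big(16n+8n(n-1)\big)=\frac{n+1}2\,n!.
\end{equation}

Wedge \eqref{Fock} with the cocycle, or with its Hodge star, and take the coefficient of the volume form. This gives the $K_v$-invariant vectors
\[\Xi_0=\sum_I\pm\varphi^0_{I^c}\otimes f_I,\qquad\Xi_1=\sum_I\varphi^1_I\otimes f_I.\]
Put $\cZ_j=\int_{H(F_v)}\langle h\Xi_j,\Xi_j\rangle\,dh$.

\begin{prop}\label{Arch}
We have $\cZ_0=\cZ_1>0$.
\end{prop}
\begin{proof}
The element $-1$ fixes each $\Xi_j$. Let $a_t$ be the hyperbolic rotation in the plane of $e_0$ and $e_1$, and abbreviate $\sh=\sinh t$, $\ch=\cosh t$. Up to a common positive constant, $\cZ_j=\int_0^\infty\langle a_t\Xi_j,\Xi_j\rangle\sh^{2n-2}dt$.

\emph{The Weil representation.} The generator of $a_t$ acts by $\pm(R-R^*)$, where $R=\sum_aA_{0a}A_{1a}$. The operators $R$ and $R^*$ generate $\mathfrak{sl}_2$. Their commutator $[R^*,R]$ is $n$ plus the degree in the variables $A_{0a},A_{1a}$.

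Clearly $R^*\varphi^0_{I'}=0$. Also $R^*\varphi^1_I=0$, since $(-1)^a\partial D_{I,a}/\partial A_{1b}$ is antisymmetric in $(a,b)$ while $d\bar\tau_{ba}$ is symmetric. A unit lowest weight vector of weight $m$ has matrix coefficient $\ch^{-m}$, and orthogonal lowest weight vectors generate orthogonal modules. So the matrix coefficients of $a_t$ on each family are diagonal. The weight of $\varphi^0_{I^c}$ is $n$ if $1\in I$, and $n+1$ otherwise. The weight of $\varphi^1_I$ is $n+2$ if $1\in I$, and $n+1$ otherwise.

\emph{The representation $\sigma_v$.} By uniqueness, $\sigma_v$ extends to $\OO(V_v)$. We choose the extension so that the $f_I$ transform under $\OO(2n-1)$ like the $\varpi_I$. Since $a_t$ commutes with $\OO(2n-2)$, the matrix $\langle a_tf_I,f_{I'}\rangle$ is diagonal. Call its entry $\alpha(t)$ if $1\in I$, and $\beta(t)$ otherwise. These functions are real, as one sees by conjugating with the reflection in $e_1$. They equal $1$ at $t=0$, and are $O((1+t)e^{-(n-1)t})$ by temperedness.

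Fix $I_0$. The form $h\mapsto\sum_I\langle hf_I,f_{I_0}\rangle\varpi_I$ on hyperbolic space is closed and coclosed. In Euclidean polar coordinates, write the constant form $dx_{I_0}$ as $t^{n-2}dt\wedge\mu+t^{n-1}\mu'$. Here $\mu,\mu'$ are forms on the sphere, with $d\mu=(n-1)\mu'$. In geodesic polar coordinates our form is then
\[\alpha\sh^{n-2}dt\wedge\mu+\beta\sh^{n-1}\mu'.\]
Its Hodge star has the same shape in degree $n$, with $\alpha$ and $\beta$ exchanged. Since both forms are closed,
\begin{equation}\label{ODE}
(\beta\sh^{n-1})'=(n-1)\,\alpha\sh^{n-2},\qquad(\alpha\sh^n)'=n\,\beta\sh^{n-1}.
\end{equation}
These equations show that neither function has a first zero. So $\alpha,\beta>0$.

\emph{The integrals.} The sets $I$ with $1\in I$ and those with $1\notin I$ are in proportion $n-1$ to $n$. By \eqref{norms}, up to a common positive constant, $\cZ_0=T_0$ and $\cZ_1=\frac{n+1}2T_1$, where
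\begin{align*}
T_0&=\int_0^\infty\big((n-1)\alpha\ch^{-n}+n\beta\ch^{-n-1}\big)\sh^{2n-2}dt,\\
T_1&=\int_0^\infty\big((n-1)\alpha\ch^{-n-2}+n\beta\ch^{-n-1}\big)\sh^{2n-2}dt.
\end{align*}
Put $T=\int_0^\infty\alpha\sh^{2n}\ch^{-n-2}dt>0$. Then $T_0-T_1=(n-1)T$. By the second equation of \eqref{ODE},
\[(\alpha\sh^{2n-1}\ch^{-n-1})'=\big((n-1)\alpha\ch^{-n}+n\beta\ch^{-n-1}\big)\sh^{2n-2}-(n+1)\alpha\sh^{2n}\ch^{-n-2}.\]
The function being differentiated vanishes at $0$ and at $\infty$. So $T_0=(n+1)T$ and $T_1=2T$, and the proposition follows.
\end{proof}

\subsection{The inner product formula}
We use three known results.
\begin{enumerate}
\item[(a)] Let $\tilde\sigma_v$ be an irreducible representation of $\OO(V_v)$, and let $j(\tilde\sigma_v)$ be the least $j$ for which it has a nonzero lift to $\Sp_{2j}$. Then $j(\tilde\sigma_v)+j(\tilde\sigma_v\otimes\det)=2n$ \cite{SZ}.
\item[(b)] Let $\tilde\sigma$ be an irreducible tempered cuspidal representation of $\OO(V)(\A)$. Suppose that its lifts to $\Sp_{2j}$ vanish for $j<n$, and that $L^S(s,\tilde\sigma)$ is holomorphic at $1$. Then its lift to $G$ is cuspidal. For $f,f'\in\tilde\sigma$ and Schwartz functions $\psi,\psi'$, all unramified outside $S$,
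\[\langle\theta(\psi,f),\theta(\psi',f')\rangle=C_S\,L^S(1,\tilde\sigma)\int_{\OO(V)(F_S)}\langle\rho(h)\psi_S,\psi'_S\rangle\langle hf,f'\rangle\,dh.\]
The integral converges absolutely, and $C_S\ne0$ depends only on $V$ and $S$ \cite[\S11]{GQT}.
\item[(c)] At a finite place $v$, the local integral in (b) is not identically zero if $j(\tilde\sigma_v)\le n$ \cite[\S11]{GQT}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{Isometry}]
Given $\phi$, choose a finite set $S$ that contains $w$ and the real places, and outside which all data are unramified. Let $\tilde K^S$ be the product of the unramified maximal compact subgroups of $\OO(V_v)$ for $v\notin S$. For a form $f\in\sigma$ unramified outside $S$, define a cusp form $\tilde f$ on $\OO(V)(\A)$ by
\[\tilde f(\gamma hk)=f(h)\qquad(\gamma\in\OO(V)(F),\ h\in H(\A),\ k\in\tilde K^S),\]
and by zero elsewhere. The lift of $\tilde f$ from $\OO(V)$ is a fixed nonzero multiple of the lift of $f$ from $H$.

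For $h\in\OO(V)(F_S)$ we claim that
\begin{equation}\label{support}
\langle h\tilde f,\tilde f'\rangle=0\quad\text{unless }h\in H(F_S).
\end{equation}
The two functions have disjoint supports unless $\det h_v$ is the same for all $v\in S$. If it is $-1$ for all $v\in S$, then their restrictions to $H(\A)$ generate disjoint representations of $H(F_w)$, by (OUT). This proves the claim.

The $\tilde f$ attached to the coefficients of $\eta$ generate a finite sum of irreducible tempered cuspidal representations $\tilde\sigma$. By (OUT), each satisfies $\tilde\sigma_w\cong\tilde\sigma_w\otimes\det$. So $j(\tilde\sigma_w)=n$ by (a), and (b) applies. Lifts of non-isomorphic summands are orthogonal, by Howe duality. For isomorphic summands we apply (b) to diagonally embedded copies and polarize. Hence the formula in (b) holds for the $\tilde f$ themselves. By \eqref{support} its integral runs only over $H(F_S)$.

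Write $\sigma=\sigma_f\otimes\bigotimes_{v\in\Sigma}\sigma_v$. The coefficients of $\eta$ are $f^\infty\otimes\bigotimes_vf_{I_v}$ for a single vector $f^\infty\in\sigma_f$. The integral therefore factors:
\[\|\Theta(\phi,\eta_J)\|^2=\mathcal B(\phi)\,\cZ_0^{\,\delta-|J|}\cZ_1^{\,|J|},\]
where $\mathcal B(\phi)$ does not depend on $J$. The equality of norms follows from Proposition \ref{Arch}.

We turn to nonvanishing. The squared norm is a sum of nonnegative terms indexed by the $\tilde\sigma$, so one nonzero term is enough. By \eqref{support}, the $\OO(V)(F_S)$-module generated by the $\tilde f$ is induced from the $H(F_S)$-module generated by the $f$. Fix an irreducible summand $\bigotimes_{v\in S}\sigma_v$ of the latter. Then every choice of irreducible $\tilde\sigma_v\subset\Ind\sigma_v$ occurs.

At a finite place, (a) lets us choose $\tilde\sigma_v$ with $j(\tilde\sigma_v)\le n$. By (c) and irreducibility, for any given nonzero vector the integral over the finite places is nonzero for some Schwartz function. At a real place, the integral over $H(F_v)$ is positive and is a sum of contributions from the two extensions. We choose one whose contribution is nonzero. With (L), this gives a nonzero term.

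Finally, the lifts have infinitesimal character $(n-1,\dots,1,0)$ at each real place \cite{Prz}. This is the infinitesimal character attached to $\omega^n$. The Laplacian is given by the Casimir operator \cite{Har}, and so it kills them.
\end{proof}

\subsection{Completion of the proof}
\begin{proof}[Proof of Theorem \ref{Main}]
By Theorems \ref{Rational} and \ref{Isometry}, the forms $c\,\Theta(\phi,\eta)$ with $\phi\in\cS_f$ make up a nonzero $G(\A_f)$-stable space of rational holomorphic cusp forms. Let $\Pi_f$ be an irreducible subspace. By Theorem \ref{Isometry}, the rule
\[c_J:\Theta(\phi,\eta)\longmapsto\Theta(\phi,\eta_J)\]
is a well-defined equivariant isometry into the harmonic cusp forms of degree $|J|$. The images for different $J$ are orthogonal, since they have different multidegrees.

Define $\Psi$ linearly by $\Psi([\eta_J])=c_J|_{\Pi_f}$. It is an isometry once the norm on $\Pi_f$ is suitably scaled. If $[\xi]\in\cE^k$, then $\Psi([\xi])$ sends $c\,\Theta(\phi,\eta)$ to $c\,[\Theta(\phi,\xi)]$. This class is rational by Theorem \ref{Rational}, since $k\le\delta<nd$. Thus $\Psi(\cE^k)\subset\cH^k$.

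Now let $\delta=d$. Almost all local components of $\Pi_f$ are tempered, so its Arthur parameter is generic. Its transfer to $\GL_{2n+1}$ is thus a sum of distinct self-dual cuspidal representations \cite{Art}. The transfer of a noncuspidal eigensystem contains a summand of the form $\tau\boxplus\tau^\vee$. So only cusp forms contribute to the $\Pi_f$-part of $H^k$.

Let $\Pi'_\infty\otimes\Pi_f$ be a cuspidal representation that contributes. Its infinitesimal character is integral, so the exponents of its archimedean parameters lie in $\frac12\mathbb Z$. By genericity they have absolute value less than $\frac12$, so they vanish. Hence $\Pi'_\infty$ is tempered, and the representation has multiplicity one \cite[Theorem 1.5.2]{Art}.

By a theorem of Mirkovi\'c, a tempered representation with $\bar\partial$-cohomology is a discrete series or a nondegenerate limit of discrete series. Its Harish-Chandra parameter is determined by the bundle, and its cohomology is one-dimensional; see \cite[\S3]{Har}. For the parameter $(n-1,\dots,1,0)$ there are two chambers, and they give degrees $0$ and $1$. So $\Pi_f$ occurs in $H^k$ at most $\binom dk$ times, and $\Psi$ is bijective.

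The equivalence of the two conjectures now follows from \eqref{sameM}.
\end{proof}

The maps $c_{J'}c_J^{-1}$ are the generalized complex conjugations of the introduction. Through $\Psi$, the action of \cite{PV} becomes an action on coherent cohomology, and for $\delta=d$ one action is rational exactly when the other is. So the comparison also holds for the finer conjectures on classes.

The extreme degrees $0$ and $d$ are not Serre dual. They are nevertheless related by Poincar\'e duality on $M_U$.

\begin{cor}
Let $\delta=d$. For nonzero $f_{\min}\in\cH^0$ and $f_{\max}\in\cH^d$,
\[\frac{\langle f_{\min},f_{\min}\rangle}{\langle f_{\max},f_{\max}\rangle}\in\Qb^\times\cdot\Big(\int_{M_U}\eta\wedge*\bar\eta\Big)^2.\]
\end{cor}
\begin{proof}
Choose $a\ne0$ with $a[\eta_\Sigma]\in\cE^d$. The class $[\bar\eta]$ is rational, so $a\int\eta_\Sigma\wedge\bar\eta=\pm a\|\eta\|^2$ lies in $\Qb^\times$. By Theorem \ref{Main} the ratio lies in $\Qb^\times|a|^{-2}$.
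\end{proof}

\section{The dihedral case}\label{DihSec}
Let $E'/E$ be as in Theorem \ref{Dih}, with quadratic character $\epsilon$ and involution $\varsigma$. Let $F'$ be the maximal totally real subfield of $E'$. The representation $\pi$ is induced from a Hecke character $\chi$ of $E'$. This character restricts to $\epsilon$ on $\A_E^\times$ and has the form $(z/|z|)^{\pm1}$ at each infinite place.

Such characters exist by class field theory, since $E'$ is a CM field. The condition $\Ad\pi\not\cong\Ad\pi^c$ says that $(\chi\chi^c)^2\ne1$. It can be achieved in infinitely many ways, by multiplying $\chi$ by $(\mu/\mu^\varsigma)\circ N_{E'/F'}$ for finite order characters $\mu$ of $F'$.

Let $T$ be the norm one torus of $E'/E$. We index the infinite places of $E$ by the real places $v$ of $F$, and identify $T(E_v)$ with $\C^\times$ so that $\chi_v(t)=t/\bar t$. Put $r_v=\log|t_v|$. Let $\Delta$ be a subgroup of finite index in the units of $T(E)$ that consists of totally positive elements of $F'$. The $r_v$ embed $\Delta$ as a lattice in $\R^d$. We view an element of $\wedge^k\Hom(\Delta,\Qb)$ as a constant form $\kappa=\sum_{|J|=k}\kappa_J\,dr_J$ on $\R^d/\Delta$.

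\subsection{The Betti periods}
\begin{prop}\label{Betti}
There are signs $\varepsilon_v$ such that, with $\varepsilon_J=\prod_{v\in J}\varepsilon_v$,
\[\cE^k=\Big\{\sum_{|J|=k}\varepsilon_J\kappa_J[\eta_J]\ :\ \kappa\in\wedge^k\Hom(\Delta,\Qb)\Big\}.\]
\end{prop}
\begin{proof}
We apply Lemma \ref{Index}, with $Z$ a point, to the dual pair $T\times\SL_2$ over $E$. Its symplectic space is $W=E'\otimes_EE^2$, which we regard as a space over $\Q$.

\emph{The abelian variety.} At each $v$, the space $W_v$ is a sum of two dual Lagrangian planes $\C^2$. The group $T(E_v)\times\SL_2(E_v)$ acts on it through $(t,g_1)\mapsto g=tg_1\in\GL_2(\C)$. Give the first plane the conjugate complex structure. In the resulting holomorphic column coordinates, $g$ acts by $(z_1,z_2)\mapsto(\bar gz_1,\tp g^{-1}z_2)$. This complex structure comes from a CM type of $E'$. So for any lattice $\Lambda\subset W$, the torus $B=W_\R/\Lambda$ is an abelian variety defined over $\Qb$.

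After scaling $z_2$ by a real constant, we may realize the local Schr\"odinger--Weil representation on Schwartz functions of $x\in\C^2$ by
\[\rho(z)f(x)=e\big(\RE\tp z_2(x+\tfrac12\bar z_1)\big)f(x+\bar z_1),\qquad\rho(g)f(x)=|\det g|^{-1}f(g^{-1}x).\]
The Hermitian form $\mathsf h_v(z)=2\IM(\tp\bar z_1z_2)$ has signature $(2,2)$. Take $\Lambda$ so small that the symplectic form is even on it. Let $\cL$ be the line bundle on $B$ with Hermitian form $\mathsf h=\sum_v\mathsf h_v$ and trivial semicharacter. It has index $2d$. It is symmetric, hence defined over $\Qb$.

At the finite places we use the usual model on $\Qb$-valued Schwartz functions on $\A_{E',f}$. Let $\cS$ be the subspace fixed by $\Lambda\otimes\widehat{\mathbb Z}$. It is the irreducible representation, of dimension $|\chi(\cL)|$, of the finite Heisenberg group of $\cL$. Write $\theta$ for the theta functional. For $\phi\in\cS$ and an archimedean vector $f$, the function $e^{\pi\mathsf h(z)/2}\theta(\phi\otimes\rho(z)f)$ is a smooth section of $\cL$.

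\emph{The form.} Let $P$ range over the positive Hermitian $2\times2$ matrices, on which $g$ acts by $P\mapsto\tp\bar g^{-1}Pg^{-1}$. Put
\[f_P(x)=e^{-\pi\tp\bar xPx},\qquad\zeta=P(x+\bar z_1)-i\bar z_2,\qquad\varphi'_v=e^{\pi\mathsf h_v(z)/2}\rho(z)f_P\;d\zeta_1\wedge d\zeta_2.\]
This is a mixed form in $(z,P)$. Expanding the exponents gives
\[\varphi'_v=\exp\big(-\pi\,\tp(\bar x+z_1)\zeta+\pi i\,\tp z_2x\big)\,d\zeta_1\wedge d\zeta_2.\]
The coefficient is holomorphic in $(z,\zeta)$, so $\varphi_v'$ is $D$-closed. When $g$ acts on $(x,z,P)$, the vector $\zeta$ is multiplied by $\tp\bar g^{-1}$. Hence
\[g^*\varphi'_v=\frac{\det g}{|\det g|}\rho(g)\varphi'_v=\chi_v(t)\rho(g)\varphi'_v.\]

It follows that $\vartheta'_\phi=\theta(\phi\otimes\bigwedge_v\varphi'_v)$ is invariant under $\Delta\times\Gamma_1$, for small enough $\Delta$ and a small congruence subgroup $\Gamma_1\subset\SL_2(E)$. Write $P=e^{-2r_v}P_1$ with $\det P_1=1$. This identifies the space of $P$ with $\R\times\mathbb H^3$. Put $N=\Gamma_1\backslash(\mathbb H^3)^d$. By Lemma \ref{Index} there is $c'\ne0$ such that
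\begin{equation}\label{torus}
c'\,[0^*\vartheta'_\phi]\in H^{2d}(\R^d/\Delta\times N,\Qb)\qquad(\phi\in\cS).
\end{equation}

\emph{Its components.} At $P=1$ we have $dP=-2\,dr_v+\sum_{\alpha=1}^3s_\alpha\varpi_\alpha$. Here the $s_\alpha$ are the Pauli matrices and the $\varpi_\alpha$ are an orthonormal coframe of $\mathbb H^3$. Put $q_\alpha(x)=\det(x,s_\alpha x)$. Then $\det(s_1x,s_2x)=-iq_3(x)$, and similarly for cyclic permutations. So at $P=1$, on $z=0$,
\[\varphi'_v=-\sum_\alpha q_\alpha f_1\cdot\big(2\,dr_v\wedge\varpi_\alpha+i*\varpi_\alpha\big).\]

Let $\eta'$ be the theta lift of $\chi|_T$ formed with a finite vector $\phi$ and with the archimedean data $\sum_\alpha q_\alpha f_1\varpi_\alpha$. It is a form of degree $(1,\dots,1)$ on $N$. The lift of $\chi|_T$ is a nonzero irreducible cuspidal representation contained in the restriction of $\pi$ to $\SL_2(\A_E)$ \cite{ST,LL}. The image of $q_\alpha f_1$ in the local lift is nonzero, because
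\[\int_{\C^\times}\chi_v(t)\rho(t)(q_\alpha f_1)\,d^\times t\]
is a nonzero multiple of $q_\alpha(x)|x|^{-4}$. So we may choose a $\Qb$-valued $\phi$ with $\eta'\ne0$.

Let $U_T\subset T(\A_{E,f})$ be an open compact subgroup that fixes $\phi$ and on which $\chi$ is trivial. Let $t_j$ represent $T(E)\backslash T(\A_{E,f})/U_T$. The vector $\phi_\chi=\sum_j\chi(t_j)\rho(t_j)\phi$ is $\Qb$-valued, and we may assume that it lies in $\cS$. For a constant form $\kappa$ of degree $k$, the formula for $\varphi'_v$ gives
\[c'\int_{\R^d/\Delta}0^*\vartheta'_{\phi_\chi}\wedge\kappa=C\,(i/2)^k\sum_{|J|=k}\varepsilon_J\kappa_J\,\eta'_J,\]
with $C\ne0$ independent of $\kappa$ and $k$. The signs come from moving all the $dr_v$ to the front. If the places are numbered $1,\dots,d$, then $\varepsilon_v=(-1)^{d-v}$, up to the choice of orientations. By \eqref{torus}, this class is rational when $\kappa\in\wedge^k\Hom(\Delta,\Qb)$.

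\emph{Return to $\pi$.} The $\pi_f$-part of the rational cohomology of $\PGL_2/E$ is $\pi_f\otimes\cE^*$, with $\pi_f$ taken over $\Qb$. Restriction to $\SL_2$ is rational and commutes with the partial stars, and harmonic cusp forms inject into cohomology. So the image of restriction is $Q\otimes\cE^*$, for a quotient space $Q$ of $\pi_f$. Thus $C[\eta'_J]=q\otimes[\eta_J]$ for a single nonzero $q\in Q\otimes\C$.

Taking $\kappa=1$ shows that $q\in Q$. For general $\kappa$ we conclude that $\sum_J\varepsilon_J\kappa_J[\eta_J]\in\cE^k$. These classes form a space of dimension $\binom dk$, so they exhaust $\cE^k$.
\end{proof}

\subsection{Completion of the proof}
\begin{proof}[Proof of Theorem \ref{Dih}]
Theorem \ref{Main} applies with $\delta=d$, by Lemma \ref{PGL2}. The adjoint motives here are sums of motives induced from algebraic Hecke characters. The motive $\Ad\sigma$ contains the Artin motive $\Ind_E^\Q\epsilon$. The Deligne cohomology of this summand has dimension $d$, so by \S\ref{Mot} it is all of the Deligne cohomology of $\Ad\Pi$. Its integral motivic cohomology is $\Delta\otimes\Qb$, and its regulator is $(r_v)_v$. Hence $\cM^*=\Hom(\Delta,\Qb)$, and after a common algebraic rescaling the $dr_v$ are orthonormal.

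The $\eta_J$ are orthogonal and have the same norm. By Proposition \ref{Betti} and Theorem \ref{Main}, the map
\[\wedge^k\cM^*\otimes\cH^0\longrightarrow\cH^k,\qquad\kappa\otimes f\longmapsto\sum_{|J|=k}\varepsilon_J\kappa_J\,c_J\circ f,\]
is a $\Qb$-linear isometric isomorphism for every $k$. This is Conjecture \ref{Oh}.
\end{proof}

The last formula describes the rational classes themselves, and not only their norms. It has the following consequence.

\begin{cor}
In Theorem \ref{Dih}, suppose $d\ge2$. Then none of the $d$ lines of $\cH^1\otimes\C$ contributed by the individual members of the archimedean $L$-packet is defined over $\Qb$.
\end{cor}
\begin{proof}
If the line indexed by $v$ were rational, a nonzero multiple of $r_v$ would take algebraic values on $\Delta$. But $r_v(\Delta)$ contains the logarithms of two multiplicatively independent positive algebraic numbers. Their ratio is transcendental by the Gelfond--Schneider theorem.
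\end{proof}

\end{document}
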